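\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\diag}{\mathop{\mathrm{diag}}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}
\title{The transition from Poisson to Ginibre statistics\\ in the non-Hermitian Rosenzweig--Porter ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H=A_0+(\tau/n)^{1/2}X$, where $A_0$ is an $n\times n$ diagonal matrix whose iid entries have a density in the complex plane, and $X$ has iid entries. We show that the local eigenvalue statistics pass from Poisson to Ginibre in a window $1/\tau=c\log n+O(1)$, and we find the limit inside the window. It is a new one-parameter family of stationary point processes, for which we give all correlation functions. The family is universal: it depends neither on the density of the diagonal entries nor on the law of the entries of $X$, which may be real or complex and need only $2+\delta$ moments.
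\end{abstract}

\section{Introduction}
The non-Hermitian Rosenzweig--Porter ensemble consists of the $n\times n$ matrices
\begin{equation}\label{H}
H=A_0+(\tau_n/n)^{1/2}X,\qquad A_0=\diag\{a_1,\dots,a_n\},
\end{equation}
where the $a_i$ are iid points of the complex plane, $\tau_n>0$, and $X$ has iid centered entries of unit variance. We speak of the \emph{Gaussian case} if these entries are standard complex Gaussian variables.

Without the second term the eigenvalues form, locally, a Poisson process. Without the first term, in the Gaussian case, they form the Ginibre process \cite{Gin}, whose correlation functions are
\begin{equation}\label{Gin}
\det\{K(\zeta_i,\zeta_j)\}_{i,j=1}^k,\qquad K(\zeta_1,\zeta_2)=\pi^{-1}e^{\zeta_1\bar\zeta_2-|\zeta_1|^2/2-|\zeta_2|^2/2}.
\end{equation}
Since the work of Grobe, Haake and Sommers \cite{GHS}, these two processes have served as the signatures of integrable and of chaotic dissipative quantum systems. The ensemble (\ref{H}) is the basic model for the passage from one to the other.

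For the original Hermitian ensemble \cite{RP} this passage is well understood. It takes place at $\tau_n\sim 1/n$, and the two-point function in the crossover was computed in the 1990s by Pandey \cite{Pan}, Guhr \cite{Guhr}, and Kunz and Shapiro \cite{KS}. See \cite{LSY} for universality above the transition, and \cite{FSS} and its references for eigenvectors.

The usual Hermitian tools, namely an explicit joint density of eigenvalues and the Dyson Brownian motion, are not available for (\ref{H}), and the known results concern the two extreme regimes. For fixed $\tau$, Ginibre statistics were proved by Zhang \cite{Zh} when $A_0$ has finitely many distinct diagonal entries, and by Afanasiev, M.~Shcherbina and T.~Shcherbina \cite{ASS} for the second correlation function and a general $A_0$. Maltsev and Osman \cite{MO} allow $\tau_n\to0$, but for deformations whose resolvents behave like those of iid matrices. Poisson and Ginibre statistics for Gaussian block band matrices are treated by Han \cite{Han}. For the ensemble (\ref{H}) itself, De Tomasi and Khaymovich \cite{DK} argued that eigenvectors localize as soon as $\tau_n$ is a negative power of $n$, and rigorous results on eigenvectors were obtained by Cipolloni, Erd\H{o}s and Henheik \cite{CEH}. We know of no description of the limiting eigenvalue statistics inside the transition. In applications, intermediate statistics are often fitted by a two-dimensional Coulomb gas with $0<\beta<2$, following \cite{AKMP}.

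In this paper we locate the transition and determine the statistics inside it. We work under the following conditions.

\medskip
\textit{Assumptions (A1)--(A2)}:
\begin{enumerate}
\item[(A1)] The $a_i$ have a bounded, compactly supported density $\rho$ on $\C$. It is continuous at the point $z_0$, and $\rho_0:=\rho(z_0)>0$.
\item[(A2)] The entries of $X$ are iid, real or complex, and independent of $A_0$. Their law does not depend on $n$, and $\E X_{11}=0$, $\E|X_{11}|^2=1$, $\E|X_{11}|^{2+\delta}<\infty$ for some $\delta\in(0,1]$.
\end{enumerate}
Let $\Xi^{(n)}$ be the point process of the eigenvalues of
\begin{equation}\label{scaled}
\sqrt{\pi\rho_0n}\,(H-z_0)=\diag\{b_1,\dots,b_n\}+\sqrt t\,X,\qquad b_i=\sqrt{\pi\rho_0n}\,(a_i-z_0),\quad t=\pi\rho_0\tau_n.
\end{equation}
We always label the $b_i$ in the order of increasing modulus. Point processes converge in law with respect to the vague topology, and correlation functions are the densities of factorial moment measures. The parameter of the transition is
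\begin{equation}\label{s_n}
s_n=\frac1{\pi\rho_0}\Big(\int\frac{\rho(a)\,d^2a}{|a-z_0|^2+(\pi\rho_0n)^{-1}}-\frac1{\tau_n}\Big)=(1+o(1))\log n-\frac1{\pi\rho_0\tau_n}.
\end{equation}
For example, $s_n=\log(n+1)-1/\tau_n$ for the uniform law on the unit disc and $z_0=0$.

\begin{theorem}\label{t:1}
There are point processes $\Xi_s$, $s\in\mathbb R$, depending neither on $\rho,z_0$ nor on the law of $X_{11}$, such that under (A1)--(A2) the following holds.
\begin{enumerate}
\item[(i)] If $s_n\to s\in\mathbb R$, then $\Xi^{(n)}$ converges to $\Xi_s$.
\item[(ii)] If $s_n\to-\infty$, then $\Xi^{(n)}$ converges to the Poisson process of intensity $1/\pi$.
\item[(iii)] If $s_n\to+\infty$ and $\tau_n\to0$, then in the Gaussian case $\Xi^{(n)}$ converges to the Ginibre process.
\end{enumerate}
\end{theorem}
The main assertion is (i). The other two show that the window contains the whole transition; we prove (iii) only for Gaussian entries. In that case, for $\tau_n=\alpha/\log n$, the level line $\pi\alpha\rho(z)=1$ separates a Poisson region of the spectrum from a Ginibre region.

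To write the correlation functions of $\Xi_s$, fix $k$ and $u\ge1$, and put $Z=\diag\{\zeta_1,\dots,\zeta_k\}$, $\Delta(\zeta)=\prod_{i<j}(\zeta_i-\zeta_j)$ and $r=2k^2$. We integrate over three $k\times k$ matrices: a complex $Q$, a Hermitian $S$, and a strictly upper triangular $T_+$, with Lebesgue measure on their independent real coordinates. Set $T=Z+T_+$, $P=u^2+iS$, and
\begin{equation}\label{MN}
M_i=\begin{pmatrix}b_i-Z&-Q\\ Q^*&(b_i-Z)^*\end{pmatrix},\quad N_i=(b_i-T)(b_i-T)^*+P,\quad
\cW=\Big\langle\det\sum_iM_i^{-1}\otimes\phi_i\phi_i^*\Big\rangle.
\end{equation}
Here $\phi_i\in\C^k$, and $\langle\cdot\rangle$ is computed by the Wick rule with $\langle\phi_i\phi_j^*\rangle=\delta_{ij}N_i^{-1}$, $\langle\phi_i\phi_j^t\rangle=0$. A cycle of length $l$ in a Wick pairing produces an entry of
\begin{equation}\label{Sigma}
\Sigma_l=\sum_i(M_i^{-1}\otimes N_i^{-1})^{\otimes l}.
\end{equation}
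Thus $\cW$ is a fixed polynomial in the entries of $\Sigma_1,\dots,\Sigma_r$. It is homogeneous of degree $r$ if $\Sigma_l$ is given degree $l$, and its part containing only $\Sigma_1$ is $\det\Sigma_1$. For a finite or infinite configuration $b$ and $\kappa\in\mathbb R$ define
\begin{align}\label{I}
\cI&=e^{\kappa\Tr(P-QQ^*)}\,\cW\,\prod_i\frac{\det M_i}{\det N_i}\exp\Big\{\frac{\Tr(P-QQ^*)}{1+|b_i|^2}\Big\},\\
p_k(\zeta;b,\kappa)&=\frac{|\Delta(\zeta)|^2}{2^k\pi^{2k^2+k}}\int\cI\,dQ\,dS\,dT_+.\label{p_k}
\end{align}
Finally, if $b$ is the Poisson process of intensity $1/\pi$, let
\begin{equation}\label{sigma}
\sigma(b)=\lim_{x\to\infty}\Big(\sum_{|b_i|^2\le x}\frac1{1+|b_i|^2}-\log(1+x)\Big),
\end{equation}
which is the limit of an $L^2$-bounded martingale.

\begin{theorem}\label{t:2}
The correlation functions of $\Xi_s$ are
\begin{equation}\label{p^s}
p_k^{s}(\zeta)=\E\,p_k\big(\zeta;b,-s-\sigma(b)\big),\qquad k\ge1,
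\end{equation}
where $b$ is the Poisson process of intensity $1/\pi$. For almost every $b$ the integral (\ref{p_k}) converges absolutely and does not depend on $u$. In the Gaussian case, if $s_n\to s$, the $k$th correlation function of $\Xi^{(n)}$ converges to $p_k^s$ uniformly on compact sets.
\end{theorem}

\begin{theorem}\label{t:3}
The process $\Xi_s$ is invariant under translations and rotations and has intensity $1/\pi$. Its law is continuous in $s$. It tends to the Poisson process as $s\to-\infty$ and to the Ginibre process as $s\to+\infty$. For every finite $s$ and all large $\ell$,
\begin{equation}\label{neither}
p_2^s(\zeta_1,\zeta_2)\le C_s|\zeta_1-\zeta_2|^2\quad(|\zeta_1-\zeta_2|\le1),\qquad
\Prob\{\Xi_s\text{ has no points in }|\zeta|<\ell\}\ge\tfrac12e^{-4\ell^2}.
\end{equation}
\end{theorem}
The Ginibre hole probability is $e^{-(1/4+o(1))\ell^4}$ (see \cite{HKPV}), so $\Xi_s$ is neither Poisson nor Ginibre. The repulsion is at least quadratic throughout the transition, unlike the factor $|\zeta_1-\zeta_2|^\beta$ of the Coulomb gas fit.

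Parts (i) and (ii) of Theorem \ref{t:1} come from a statement about deterministic diagonals. For a configuration $b=b^{(n)}$ of $n$ points and a variance $t=t^{(n)}$ put
\begin{equation}\label{kappa}
\sigma_m=\sum_{i\le m}\frac1{1+|b_i|^2},\qquad \kappa_n=\frac1t-\sigma_n,
\end{equation}
and consider the following conditions, where $n\to\infty$, possibly along a subsequence:
\begin{enumerate}
\item[(B1)] for some $C_0$ we have $\kappa_n\ge-C_0$ and $C_0^{-1}i\le1+|b_i^{(n)}|^2\le C_0i$ for all $i\le n$;
\item[(B2)] $b_i^{(n)}\to b_i^\infty$ for each $i$, and $\kappa_n\to\kappa\in(-\infty,+\infty]$;
\item[(B3)] either $\E X_{11}^2=0$, or $\sum_{|b_i|>1}b_i^{-2}=o(\log n)$.
\end{enumerate}

\begin{proposition}\label{p:det}
Under (A2) and (B1)--(B3), the eigenvalues of $\diag\{b^{(n)}\}+\sqrt tX$ converge to a point process $\Xi(b^\infty,\kappa)$ whose law depends only on $b^\infty$ and $\kappa$. Moreover, $\Xi(b^\infty,+\infty)=b^\infty$.
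\end{proposition}

The guiding idea is taken from \cite{ASS}. There, commuting and anticommuting Gaussian variables give an integral of fixed dimension in which the deformation survives only through a few scalars, and the limit is identified by comparison with a simpler deformation having the same scalars. In Section \ref{s:2} we derive such an integral for every $k$. Inside the window it has no large parameter, but the variance and all distant $b_i$ together enter only through the scalar $\kappa$. Above the window a saddle point appears, and in Section \ref{s:3} we compare with $A_0=0$ as in \cite{ASS}. In Section \ref{s:4} we compare instead with a smaller matrix having the same $\kappa$, removing the points $b_i$ one at a time. This works for general entries and avoids the moment problem for (\ref{p^s}). The main results are deduced in Section \ref{s:5}, and two auxiliary lemmas are in the Appendix.

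Several other tools are borrowed. The partial Schur decomposition \cite{EKS} was combined with Grassmann integration in \cite{Fy18,MO}; see also \cite{Fy25} for one-point formulas. Section \ref{s:4} uses the Lindeberg method for multi-affine polynomials (cf.\ \cite{MOO}) and the orthogonality of minors, as in \cite{BCG}. Constructing a limit in a logarithmic window as a Cauchy sequence, by a Lindeberg principle, is also the strategy of \cite{CSZ} for two-dimensional directed polymers.

\section{Integral representation}\label{s:2}
In Sections \ref{s:2} and \ref{s:3} the configuration $b$ is deterministic, $B=\diag\{b\}$, and $X$ is Gaussian. We assume $|\zeta_j|\le R$, and constants may depend on $k$ and $R$. We write
\begin{equation}\label{lambda}
\lambda_i=(u^2+|b_i|^2)^{1/2},\quad e(u)=\sum_i\lambda_i^{-3},\quad
\kappa(u,z)=\frac1t-\sum_i\frac1{u^2+|b_i-z|^2},\quad\kappa(u)=\kappa(u,0).
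\end{equation}
For $|z|\le R$ and $u\ge1$ we have $u^2+|b_i-z|^2\asymp\lambda_i^2$, and hence
\begin{equation}\label{kz}
|\kappa(u,z)-\kappa(u)|\le C_1e(u).
\end{equation}

\subsection{Basic formulas}
Let $H$ be an $n\times n$ matrix with simple spectrum. An ordered $k$-tuple $\zeta$ of distinct eigenvalues determines an $n\times k$ isometry $V$, unique up to the phases of its columns, such that $HV=VT$ with $T=Z+T_+$. In an orthonormal basis extending $V$ we have $H=\left(\begin{smallmatrix}T&H_{12}\\0&H'\end{smallmatrix}\right)$. Lebesgue measure $dH$, summed over the $k$-tuples, becomes
\begin{equation}\label{Schur}
\pi^{-k}|\Delta(\zeta)|^2\prod_{j=1}^k|\det(H'-\zeta_j)|^2\;\delta(V^*V-I)\,dV\,d\zeta\,dT_+\,dH_{12}\,dH'.
\end{equation}
This is the $k$-fold iteration of the case $k=1$; see \cite{Fy18,MO}. The invariant measure $\pi^{-k}\delta(V^*V-I)dV$ has mass $\prod_{j=1}^k\pi^{n-j}/(n-j)!$, the product of the volumes of $\C P^{n-j}$.

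For an $m\times m$ matrix $B'$ and a Gaussian $X'$ of the same size,
\begin{equation}\label{dual}
\E\prod_{j=1}^k|\det(B'+\sqrt tX'-\zeta_j)|^2=\int\frac{e^{-\Tr QQ^*/t}\,dQ}{(\pi t)^{k^2}}
\det\begin{pmatrix}I\otimes B'-Z\otimes I&-Q\otimes I\\ Q^*\otimes I&(I\otimes B'-Z\otimes I)^*\end{pmatrix}.
\end{equation}
This identity is known (see e.g.\ \cite{MO}). To obtain it, write the determinants and their conjugates as Gaussian integrals over Grassmann vectors $\psi_j$ and $\chi_j$. The average over $X'$ gives $\exp\{-t\sum_{j,l}(\psi_j^*\chi_l)(\chi_l^*\psi_j)\}$. This equals the average over $Q$ of $\exp\{\sum_{j,l}(Q_{jl}\psi_j^*\chi_l-\bar Q_{jl}\chi_l^*\psi_j)\}$, and the Grassmann integral is again Gaussian.

On Hermitian $k\times k$ matrices, Fourier inversion reads
\begin{equation}\label{Four}
\delta(Y)=2^{-k}\pi^{-k^2}\int e^{-i\Tr SY}dS.
\end{equation}
If $N+N^*>0$, the complex measure $\pi^{-k}e^{-\phi^*N\phi}d\phi$ has mass $1/\det N$, and its normalized moments obey the Wick rule with covariance $N^{-1}$. Finally, put
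\begin{equation}\label{polar}
Y=QQ^*-u^2,\qquad Q=(u^2+Y)^{1/2}U,\quad U\in U(k).
\end{equation}
Then $dQ=c_k\,dY\,dU$ on $\{Y>-u^2\}$, where $dU$ is the Haar measure and $c_k$ depends only on $k$.

\subsection{Derivation of the representation and its limit}
\begin{proposition}\label{p:repr}
(a) For $n\ge4k^2$ and any $u\ge1$, the $k$th correlation function of $B+\sqrt tX$ equals $p_k(\zeta;b,\kappa_n)$.

(b) Under (B1)--(B2) with $\kappa<\infty$, the integral in (\ref{p_k}) for $(b^{(n)},\kappa_n)$ converges to the integral for $(b^\infty,\kappa)$, uniformly on compact sets of $\zeta$. The latter integral converges absolutely and does not depend on $u$.
\end{proposition}
We use the following bound, whose proof comes after that of the proposition.

\begin{lemma}\label{l:bound}
Put $h(y)=\min\{y,y^2\}$, $[T]=1+\|T\|$ and $y_j=\frac12(QQ^*+Q^*Q)_{jj}-u^2$. For a finite configuration, $\kappa=\kappa_n$ and $u\ge1$,
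\begin{align}\notag
|\cI|\le{}&C\,e(u)^r\,[T]^{2r}\prod_i\Big(1+\frac{c\,u^{2k-2}\|T_+\|^2}{\lambda_i^{2k}}\Big)^{-1}\Big(1+\frac{c\|S\|^2}{[T]^4\lambda_i^4}\Big)^{-1/2}\\
&\times\exp\Big\{-\sum_{j=1}^ky_j\kappa(u,\zeta_j)-c\sum_{i>r}h\big(\|Y\|/\lambda_i^2\big)\Big\}.\label{bound}
\end{align}
\end{lemma}
Note that $y_j\ge-u^2$ and $|y_j|\le\|Y\|$. The factors with $i\le J:=4k^2$ already make the first line integrable. Indeed, the integral over $S$ contributes $C([T]\lambda_J)^{2k^2}$, and $2J>2r+2k^2+k(k-1)$. Consequently,
\begin{equation}\label{apriori}
\int|\cI|\,dQ\,dS\,dT_+\le C\,e(u)^r\lambda_J^{C}\exp\Big\{u^2\sum_j\kappa(u,\zeta_j)\Big\}\qquad\text{if all }\kappa(u,\zeta_j)\ge0.
\end{equation}

\begin{proof}[Proof of Proposition \ref{p:repr}]
(a) Insert the density $(\pi t)^{-n^2}e^{-\Tr(H-B)(H-B)^*/t}$ in (\ref{Schur}) and integrate over $H_{12}$ and $H'$. The correlation function becomes
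\[
\frac{|\Delta(\zeta)|^2}{\pi^k}\int dT_+\int\frac{dV}{(\pi t)^{nk}}\,\delta(V^*V-I)\,e^{-\|BV-VT\|_{HS}^2/t}\;\E\prod_j|\det(B'+\sqrt tX'-\zeta_j)|^2,
\]
where $B'$ is the compression of $B$ to the orthogonal complement of the range of $V$. Denote the rows of $V$ by $\sqrt t\,\phi_i^*$. Then
\[
\frac{dV}{(\pi t)^{nk}}=\prod_i\frac{d\phi_i}{\pi^k},\qquad V^*V=t\sum_i\phi_i\phi_i^*,\qquad
\frac{\|BV-VT\|^2_{HS}}t=\sum_i\phi_i^*(b_i-T)(b_i-T)^*\phi_i .
\]
The matrix in (\ref{dual}) is the compression of $\cM=\bigoplus_iM_i$ to the orthogonal complement of the range of $I_{2k}\otimes V$. By Jacobi's identity for complementary minors, its determinant is, for almost all $Q$,
\[
t^{2k^2}\prod_i\det M_i\cdot\det\sum_iM_i^{-1}\otimes\phi_i\phi_i^*.
\]
Multiplying the $\delta$-function by a factor equal to $1$ on its support and using (\ref{Four}), we write
\[
\delta(V^*V-I)=t^{-k^2}2^{-k}\pi^{-k^2}\int\exp\Big\{\Tr P/t-\sum_i\phi_i^*P\phi_i\Big\}dS.
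\]
For fixed $T$ and $Q$ this inversion is legitimate. The image of our integrand under $\phi\mapsto\sum\phi_i\phi_i^*$ has an integrable density which is continuous at $I/t$, and its Fourier transform is $O(\|S\|^{-n})$.

The powers $t^{2k^2}$, $t^{-k^2}$ and the $t^{-k^2}$ of (\ref{dual}) cancel. Integration over $\phi$ leaves the integrand
\begin{equation}\label{Ifin}
e^{\Tr(P-QQ^*)/t}\,\cW\prod_i\frac{\det M_i}{\det N_i},
\end{equation}
which is $\cI$ by (\ref{kappa}). It is $e^{-\Tr QQ^*/t}$ times a polynomial in $Q,\bar Q$ of bounded degree, and by (\ref{bound}) the coefficients of this polynomial are integrable in $(S,T_+)$. So the integral converges absolutely.

(b) Let $\zeta^{(n)}\to\zeta$. For bounded $Q,S,T$ and large $|b_i|$,
\[
\frac{\det M_i}{|\det(b_i-Z)|^2}=1+\frac{\Tr QQ^*}{|b_i|^2}+O(|b_i|^{-3}),\qquad
\frac{\det N_i}{|\det(b_i-Z)|^2}=1+\frac{\Tr P}{|b_i|^2}+O(|b_i|^{-3}).
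\]
By (B1), for large $i$ the $i$th factor in (\ref{I}) is $1+O(i^{-3/2})$ and the $i$th term in (\ref{Sigma}) is $O(i^{-3l/2})$, uniformly in $n$. Hence $\cI$ converges whenever all the limiting $M_i$ are invertible, that is, almost everywhere.

By (B1) and (\ref{kz}), the numbers $\kappa(u,\zeta_j)$ are bounded for fixed $u$. Since $h(y)\ge y-1$ and $\lambda_i^2\le u^2+C_0i$, a fixed number of terms of the last sum in (\ref{bound}) bounds the second line of (\ref{bound}) by $Ce^{-\|Y\|}$. Thus dominated convergence applies. The limit does not depend on $u$, by (a) and continuity in $\zeta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:bound}]
We estimate (\ref{Ifin}). Let $D_i=\diag\{(u^2+|b_i-\zeta_j|^2)^{1/2}\}_{j=1}^k$ and $N_i^0=N_i-iS$. Treating the cases $|b_i|\ge2\|T\|$ and $|b_i|<2\|T\|$ separately, we find
\[
c\lambda_i^2[T]^{-2}\le N_i^0\le C\lambda_i^2[T]^2,\qquad \|N_i^{-1}\|\le C[T]^2\lambda_i^{-2}.
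\]
Also $|\det N_i|\ge\det N_i^0\cdot(1+\|S\|^2/\|N_i^0\|^2)^{1/2}$. The determinant of $N_i^0$ is the sum of the squared moduli of all minors of $b_i-T$, those of order $l$ taken with the weight $u^{2(k-l)}$. Keeping the principal minors and the off-diagonal entries, we get
\[
\det N_i^0\ge\det D_i^2+u^{2k-2}\|T_+\|^2 .
\]
Therefore $\prod_i\det D_i^2/|\det N_i|$ is bounded by the product in (\ref{bound}).

Let $\cV$ be the $2kn\times r$ matrix with block rows $I_{2k}\otimes\phi_i^*$. By the Cauchy--Binet formula,
\begin{equation}\label{CB}
\cW\det\cM=\sum_{|\alpha|=|\beta|=r}\det\cM\cdot\det(\cM^{-1})_{\alpha\beta}\;\big\langle\overline{\det\cV_\alpha}\,\det\cV_\beta\big\rangle.
\end{equation}
Since $\cM$ is block diagonal, a term vanishes unless $\alpha$ and $\beta$ meet the same blocks $i_1,\dots,i_r$, counted with multiplicity. Each such list corresponds to at most $C$ pairs $(\alpha,\beta)$, and the Wick average is at most $C\prod_l\|N_{i_l}^{-1}\|$. Put $\tilde\cM=\bigoplus_i(D_i\oplus D_i)^{-1}M_i$. Jacobi's identity gives
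\[
|\det\cM\cdot\det(\cM^{-1})_{\alpha\beta}|\le C\prod_i\det D_i^2\cdot\prod_l\lambda_{i_l}^{-1}\cdot|\det\tilde\cM_{\beta^c\alpha^c}|.
\]
Summation over $i_1,\dots,i_r$ produces the factor $Ce(u)^r[T]^{2r}$.

It remains to bound the last minor. The $k\times k$ diagonal blocks of $\tilde\cM\tilde\cM^*$ are $1+Y_i$ and $1+Y_i'$, where
\[
Y_i=D_i^{-1}YD_i^{-1},\qquad Y_i'=D_i^{-1}(Q^*Q-u^2)D_i^{-1},\qquad Y_i,Y_i'\ge-1 .
\]
By the Cauchy--Binet formula and Fischer's inequality, $|\det\tilde\cM_{\beta^c\alpha^c}|^2$ is at most the product of the principal minors of these blocks obtained by deleting $\beta$. If the block $1+Y_i$ meets $\beta$, its minor is at most $e^{\Tr Y_i+k}$. Otherwise we use $\log(1+y)\le y-h(|y|)/4$ and $\|Y_i\|\ge c\|Y\|/\lambda_i^2$ to get
\[
\det(1+Y_i)\le\exp\{\Tr Y_i-c\,h(\|Y\|/\lambda_i^2)\}.
\]
The same bounds hold for $Y_i'$. At most $r$ blocks meet $\beta$, and $\lambda_i$ increases with $i$. Hence
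\[
|\det\tilde\cM_{\beta^c\alpha^c}|\le C\exp\Big\{\sum_{i,j}\frac{y_j}{u^2+|b_i-\zeta_j|^2}-c\sum_{i>r}h(\|Y\|/\lambda_i^2)\Big\}.
\]
Multiplying by $|e^{\Tr(P-QQ^*)/t}|=e^{-\sum_jy_j/t}$, we obtain (\ref{bound}).
\end{proof}

\section{Saddle-point analysis}\label{s:3}
This section treats the regime in which $\kappa(u)$ nearly vanishes at a large value of $u$. The integral (\ref{p_k}) then concentrates near $QQ^*=P=u^2$.

\begin{proposition}\label{p:saddle}
Consider a sequence of finite configurations $b$, variances $t$ and numbers $u\to\infty$ such that
\begin{equation}\label{cond}
\#\{i:|b_i|\le u\}\ge\frac{u^2}2,\qquad u\,e(u)+u|\kappa(u)|\le C,\qquad\sum_i\frac{u^2}{\lambda_i^4}\to1,\qquad\sum_i\frac{ub_i}{\lambda_i^4}\to0.
\end{equation}
Then the correlation functions of $B+\sqrt tX$ converge to (\ref{Gin}) uniformly on compact sets, and the eigenvalues converge to the Ginibre process.
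\end{proposition}

\begin{proof}
Passing to a subsequence, we may assume that $\zeta$ converges and that $u\kappa(u)\to\eta\in\mathbb R$. Use (\ref{polar}) and put $Y=u\hat Y$, $S=u\hat S$. The Jacobian is $c_ku^r$. By (\ref{kz}), (\ref{bound}) and (\ref{cond}),
\[
u^r|\cI|\le C[T]^{2r}\Big(1+\frac{c\|T_+\|^2}{u^2}\Big)^{-u^2/2}\Big(1+\frac{c\|\hat S\|^2}{u^2[T]^4}\Big)^{-u^2/4}e^{C\|\hat Y\|-c\min\{\|\hat Y\|^2,\,u\|\hat Y\|\}}.
\]
The right side decreases in $u$ and is integrable for large $u$. So it suffices to find the limit of $u^r\cI$ for fixed $\hat Y,\hat S,U,T_+$.

Taking a Schur complement, we have
\[
\det M_i=\det\big((b_i-Z)(b_i-QZQ^{-1})^*+u^2+Y\big),\qquad QZQ^{-1}\to UZU^*.
\]
Thus both $\det M_i$ and $\det N_i$ have the form $\det((b_i-Z_1)(b_i-Z_2)^*+u^2+E)$, where $Z_1,Z_2$ are bounded and have eigenvalues $\zeta_1,\dots,\zeta_k$, and $\|E\|\le Cu$. The matrix under the determinant is $\lambda_i^2+O(\lambda_i)$. Expanding to the second order, we find that the logarithm of the determinant is
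\[
q_i+\frac{\Tr E}{\lambda_i^2}+\frac{u^2\Tr Z_1Z_2^*-\frac12\Tr E^2+\Tr E(\bar b_iZ_1+b_iZ_2^*)}{\lambda_i^4}+O(\lambda_i^{-3}),
\]
where
\[
q_i=2k\log\lambda_i-2\lambda_i^{-2}\,\Re(\bar b_i\Tr Z)-\lambda_i^{-4}\,\Re(\bar b_i^2\Tr Z^2).
\]
The terms $q_i$ cancel in $\det M_i/\det N_i$. Since $1/t=\kappa(u)+\sum\lambda_i^{-2}$, conditions (\ref{cond}) give
\[
e^{\Tr(P-QQ^*)/t}\prod_i\frac{\det M_i}{\det N_i}\to\exp\Big\{\Tr ZUZ^*U^*-\Tr TT^*-\tfrac12\Tr(\hat Y^2+\hat S^2)+\eta\Tr(i\hat S-\hat Y)\Big\}.
\]
Next, $Q=uU+O(1)$, so
\[
M_i^{-1}=\lambda_i^{-2}\begin{pmatrix}\bar b_i&uU\\-uU^*&b_i\end{pmatrix}+O(\lambda_i^{-2}),\qquad N_i^{-1}=\lambda_i^{-2}+O(\lambda_i^{-3}).
\]
Hence $u\Sigma_1\to\left(\begin{smallmatrix}0&U\\-U^*&0\end{smallmatrix}\right)\otimes I_k$, which has determinant $1$, while $u^l\Sigma_l=O(u^{2-2l})\to0$ for $l\ge2$. It follows that $u^r\cW\to1$.

The Gaussian integrals over $\hat Y$ and $\hat S$ depend on $\eta$ through the factors $e^{k\eta^2/2}$ and $e^{-k\eta^2/2}$, which cancel. The limit of $p_k$ is therefore the same for all sequences satisfying (\ref{cond}). One such sequence is the pure Ginibre ensemble: $b_1=\dots=b_n=0$, $t=1$, $u^2=n$. So the limit is (\ref{Gin}). These functions are bounded by $\pi^{-k}$ and thus determine the process, which gives convergence in law.
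\end{proof}

\section{Reduction of the matrix size}\label{s:4}
We now assume (A2) and (B1)--(B3), and show that the points $b_i$ with $i>L$ may be deleted if the variance is raised so as to keep $\kappa_n$ fixed.

Fix $R\ge1$. Let $\cH$ be the Hardy space of the disc $|z|<R$, where $\|F\|^2$ is the mean of $|F|^2$ over the boundary circle. By (B1), $\sigma_m\asymp\log m$, and $|b_i-z|^{-2}-(1+|b_i|^2)^{-1}=O(i^{-3/2})$ for large $i$. So there is $L_0=L_0(C_0,R)\ge16$ such that
\begin{equation}\label{L0}
|b_m|\ge2R,\qquad\sigma_m-C_0-\sum_{L_0<i\le m}|b_i-z|^{-2}\ge2\qquad(L_0\le m\le n,\ |z|\le R).
\end{equation}
For $m\ge L_0$ and an $m\times m$ matrix $W$ define a nonzero element of $\cH$ by
\[
F_m(W)(z)=\det\big(\diag\{b_1,\dots,b_m\}+W-z\big)\prod_{L_0<i\le m}(b_i-z)^{-1}.
\]
It is affine in each entry of $W$. We write $\partial_{ij}=\partial/\partial W_{ij}$ and $\nabla F=(\partial_{ij}F)_{i,j}$, with $\|\nabla F\|^2=\sum\|\partial_{ij}F\|^2$. Let $F^{(L)}$ be the function $F_L(W)$ built from $b_1^\infty,\dots,b_L^\infty$, with $W$ equal to $(\kappa+\sigma_L)^{-1/2}$ times a standard complex Gaussian matrix. Here $\sigma_L$ refers to $b^\infty$, and $W=0$ if $\kappa=\infty$.

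By a \emph{test function} we mean a map $\Phi:\cH\setminus\{0\}\to[0,1]$ which is invariant under multiplication by nonzero complex numbers and whose real Fr\'echet derivatives satisfy $\|d^j\Phi(F)\|\le C_2\|F\|^{-j}$ for $j\le3$.

\begin{proposition}\label{p:red}
For every test function $\Phi$ and every $L\ge L_0$,
\[
\limsup_{n\to\infty}\big|\E\Phi(F_n(\sqrt tX))-\E\Phi(F^{(L)})\big|\le C\,\frac{\log\log L}{\log L},
\]
where $C$ depends only on $C_0$, $C_2$, $R$ and the law of $X_{11}$.
\end{proposition}
We need only the following information on moments. It is proved at the end of the section.

\begin{lemma}\label{l:mom}
Let $W$ have independent centered entries of variance $v$. Then $\mu_m(v)=\E\|F_m(W)\|^2$ is a polynomial in $v$ with nonnegative coefficients, which does not otherwise depend on the law of $W$. Moreover, $\E\|\nabla F_m\|^2=\mu_m'(v)$, $\E\|\nabla^2F_m\|^2=\mu_m''(v)$, and
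\[
\mu_m(v)+\mu_m'(v)+\mu_m''(v)\le C\log^5m\qquad\text{for }v\le(\sigma_m-C_0)^{-1}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:red}]
\textit{Step 1: intermediate ensembles.} For $L_0\le m\le n$ put $t_m=(\kappa_n+\sigma_m)^{-1}$. Then $t_n=t$ and $t_m\le(\sigma_m-C_0)^{-1}\le\min\{1/2,C/\log m\}$. For $m>L_0$ let $g_m$ have the argument of $1/b_m$ and the modulus given by
\[
t_{m-1}-t_m=|g_m|^2t_m^2 .
\]
Then $|g_m|^2=(t_{m-1}/t_m)(1+|b_m|^2)^{-1}$ and $t_{m-1}/t_m=1+O(1/m)$. Hence
\begin{equation}\label{g}
g_m=b_m^{-1}(1+O(1/m))=O(m^{-1/2}),\qquad\sup_{|z|\le R}\big|(b_m-z)^{-1}-g_m\big|\le C/m.
\end{equation}
Define random variables $w_n=\sqrt tX_{11}$ and $w_{m-1}=w_m+\gamma_m$. Here $\gamma_m$ is an independent centered Gaussian variable in $\C=\mathbb R^2$ with
\begin{equation}\label{gamma}
\E|\gamma_m|^2=|g_m|^2t_m^2,\qquad\E\gamma_m^2=g_m^2\omega_m^2,\qquad\omega_m:=\E w_m^2.
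\end{equation}
By induction $\E|w_m|^2=t_m\ge|\omega_m|$, so such a variable exists. Since $w_m$ is $\sqrt tX_{11}$ plus a Gaussian variable, $\E|w_m|^{2+\delta}\le C$. Let $W^{(m)}$ be an $m\times m$ matrix of independent copies of $w_m$.

We claim that $\omega_L\to0$ as $n\to\infty$ for fixed $L$. We have $\omega_{m-1}=\omega_m(1+g_m^2\omega_m)$, so this is clear if $\omega_n=0$. Otherwise (\ref{g}) and (B3) give
\[
\frac1{\omega_L}=\frac1{\omega_n}-\sum_{L<m\le n}b_m^{-2}+O(1)=\frac1{\omega_n}+o(\log n),
\]
while $|1/\omega_n|\ge1/t\ge c\log n$. This proves the claim. Since also $t\to0$, the matrix $W^{(L)}$ converges in law to the matrix $W$ in the definition of $F^{(L)}$.

\textit{Step 2: cutoffs.} Put $\nu=\delta/60$ and $\varepsilon_m=m^{-7\nu}$. Choose smooth functions $\theta_1,\theta_2$ with values in $[0,1]$ as follows: $\theta_1$ is nondecreasing, vanishes on $(-\infty,-2\nu]$ and equals $1$ on $[-\nu,\infty)$; $\theta_2$ is nonincreasing, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. For $F\in\cH$ and a vector $D$ in any Hilbert space set
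\[
\Psi_m(F,D)=\Phi(F)\,\theta_1\Big(\frac{\log\|F\|}{\log m}\Big)\,\theta_2(\|D\|^2),\qquad\Psi_m(0,D)=0.
\]
The first three derivatives of $\Psi_m$ are bounded by $Cm^{6\nu}$. Write $\hat\nabla F=(F,\nabla F)$ and
\[
E_m=\E\,\Psi_m(F_m,\varepsilon_m\hat\nabla F_m),\qquad F_m=F_m(W^{(m)}).
\]
In the next two steps we prove
\begin{equation}\label{step}
E_m\ge E_{m-1}-\frac C{m\log^2m},\qquad L_0<m\le n.
\end{equation}

\textit{Step 3: removal of the last row and column.} Let $W=W^{(m)}$, let $W'$ be its upper left corner of size $m-1$, and put $F=F_{m-1}(W')$, $D=\varepsilon_m\hat\nabla F$. Expansion of the determinant along the last row and column gives
\begin{equation}\label{expand}
F_m=F+\frac{\Theta}{b_m-z},\qquad\Theta=W_{mm}F-\sum_{i,j<m}W_{im}W_{mj}\,\partial_{ij}F.
\end{equation}
By (\ref{expand}) and Lemma \ref{l:mom}, the derivatives of $F_m$ in the entries of the last row and column have total mean square at most $Cm^{-1}\log^5m$. Let $\hat\nabla'F_m$ be $\hat\nabla F_m$ without these derivatives. Since $\theta_2$ is Lipschitz,
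\begin{equation}\label{e1}
E_m=\E\Psi_m(\mathbf x_1)+O(\varepsilon_m^2m^{-1}\log^5m),\qquad\mathbf x_1=(F_m,\varepsilon_m\hat\nabla'F_m).
\end{equation}
Let $\Gamma$ be an independent matrix of size $m-1$ whose entries are independent copies of $\gamma_m$. Then $W'+\Gamma$ has the law of $W^{(m-1)}$. Put
\[
\tilde F=F_{m-1}(W'+\Gamma),\qquad\xi=g_mW_{mm},\qquad\mathbf x_2=\big((1+\xi)\tilde F,\;\varepsilon_m\hat\nabla\tilde F\big).
\]
For $l=1,2$ define $B_l$ by
\[
\mathbf x_l=(F+A_l,D)+B_l,\qquad A_1=g_m\Theta,\qquad A_2=\xi F+\sum_{i,j<m}\Gamma_{ij}\partial_{ij}F.
\]
All our functions are multi-affine, so $A_l$ and $B_l$ have mean zero given $W'$. We claim that
\begin{equation}\label{AB}
\E\|A_l\|^2\le Cm^{-1}\log^5m,\qquad\E\|B_l\|^2\le C\varepsilon_m^2m^{-1}\log^5m.
\end{equation}
For $l=1$ this follows from (\ref{g}), (\ref{expand}), Lemma \ref{l:mom} and $m^{-1}\le\varepsilon_m^2$. For $l=2$, the first component of $B_2$ is $(\tilde F-F-\sum\Gamma_{ij}\partial_{ij}F)+\xi(\tilde F-F)$ and the second is $\varepsilon_m\hat\nabla(\tilde F-F)$. With $\mu=\mu_{m-1}$, orthogonality gives
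\begin{gather*}
\E\|\tilde F-F\|^2=\mu(t_{m-1})-\mu(t_m),\qquad\E\|\nabla\tilde F-\nabla F\|^2=\mu'(t_{m-1})-\mu'(t_m),\\
\E\Big\|\tilde F-F-\sum\Gamma_{ij}\partial_{ij}F\Big\|^2=\mu(t_{m-1})-\mu(t_m)-(t_{m-1}-t_m)\mu'(t_m).
\end{gather*}
As $t_{m-1}-t_m\le C/m$, Lemma \ref{l:mom} yields (\ref{AB}).

Now
\[
\big|\Psi_m(\mathbf x_l)-\Psi_m(F+A_l,D)-d\Psi_m(F,D)B_l\big|\le Cm^{6\nu}\|B_l\|(\|A_l\|+\|B_l\|),
\]
and the term $d\Psi_m(F,D)B_l$ has mean zero. By (\ref{AB}),
\begin{equation}\label{e2}
\E\Psi_m(\mathbf x_l)=\E\Psi_m(F+A_l,D)+O(m^{-1-\nu}\log^5m).
\end{equation}

We compare the right sides for $l=1,2$ conditionally on $W'$. Both vanish unless $\|\hat\nabla F\|\le2/\varepsilon_m$. By (\ref{gamma}), the families $(\xi,\{-g_mW_{im}W_{mj}\})$ and $(\xi,\{\Gamma_{ij}\})$, viewed as real vectors, are centered and have the same covariance. So the Taylor polynomials of second order in $A_1$ and in $A_2$ have the same mean. The remainders are at most $Cm^{6\nu}\min\{\|A_l\|^2,\|A_l\|^3\}\le Cm^{6\nu}\|A_l\|^{2+\delta}$.

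For independent centered $x_i$ with bounded moments of order $2+\delta$ and vectors $v_i$ in a Hilbert space, the Marcinkiewicz--Zygmund inequality gives $\E\|\sum x_iv_i\|^{2+\delta}\le C(\sum\|v_i\|^2)^{1+\delta/2}$. Applying it once to the linear terms and twice to the bilinear term, we get
\[
\E\big(\|A_l\|^{2+\delta}\,\big|\,W'\big)\le C\big(m^{-1/2}\|\hat\nabla F\|\big)^{2+\delta}.
\]
Therefore
\begin{equation}\label{e3}
\big|\E\Psi_m(F+A_1,D)-\E\Psi_m(F+A_2,D)\big|\le Cm^{27\nu-1-\delta/2}=Cm^{-1-3\nu}.
\end{equation}

\textit{Step 4: removal of the factor $1+\xi$.} Since $\Phi$ is invariant under scalars, $\xi$ enters $\Psi_m(\mathbf x_2)$ only through
\[
f(\xi)=\theta_1\Big(\frac{\log\|\tilde F\|+\log|1+\xi|}{\log m}\Big).
\]
For $|\xi|\le1/2$ the first two derivatives of $f$ are $O(1/\log m)$. Hence for all $\xi$
\[
|f(\xi)-f(0)-df(0)\xi|\le C|\xi|^2/\log m+C|\xi|^{2+\delta}.
\]
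The variable $\xi$ is centered and independent of $W'+\Gamma$. Also $\E|\xi|^2=|g_m|^2t_m\le C/(m\log m)$ and $\E|\xi|^{2+\delta}\le Cm^{-1-\delta/2}$. Thus
\begin{equation}\label{e4}
\E\Psi_m(\mathbf x_2)=\E\Psi_m(\tilde F,\varepsilon_m\hat\nabla\tilde F)+O\big(m^{-1}\log^{-2}m\big).
\end{equation}
The monotonicity of $\theta_1$ and $\theta_2$ gives $\Psi_m(\tilde F,\varepsilon_m\hat\nabla\tilde F)\ge\Psi_{m-1}(\tilde F,\varepsilon_{m-1}\hat\nabla\tilde F)$, and the mean of the right side is $E_{m-1}$. Together with (\ref{e1}) and (\ref{e2})--(\ref{e4}), this proves (\ref{step}).

\textit{Step 5: conclusion.} Summing (\ref{step}) we obtain $\E\Phi(F_n)\ge E_n\ge E_L-C/\log L$. The function $\Psi_L$ is bounded and continuous, so by Step 1
\[
\liminf_{n\to\infty}\E\Phi(F_n)\ge\E\Phi(F^{(L)})-\Prob\{\|F^{(L)}\|\le L^{-\nu}\}-\Prob\{\varepsilon_L\|\hat\nabla F^{(L)}\|\ge1\}-\frac C{\log L}.
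\]
The second probability is at most $C\varepsilon_L^2\log^5L$. To bound the first, note that the limiting matrix $W$ has the same law as $e^{i\varphi}W$. Subharmonicity in a scalar factor in front of $W$ gives $\E\log|F^{(L)}(z)|\ge\sum_{i\le L_0}\log|b_i^\infty-z|$. Averaging over $|z|=R$ and using Jensen's inequality, we get $\E\log\|F^{(L)}\|\ge L_0\log R\ge0$. Hence, by Lemma \ref{l:mom},
\[
\E\log_-\|F^{(L)}\|\le\E\log_+\|F^{(L)}\|\le C\log\log L,
\]
and the first probability is at most $C\log\log L/\log L$. This is the required lower bound. The upper bound is the lower bound for $1-\Phi$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:mom}]
Write $F_m=\sum_\alpha c_\alpha\prod_{(i,j)\in\alpha}W_{ij}$, where $\alpha$ runs over sets of positions and $c_\alpha\in\cH$. Distinct monomials are orthogonal, so $\mu_m(v)=\sum_\alpha\|c_\alpha\|^2v^{|\alpha|}$. The formulas for the derivatives follow in the same way. Counting the monomials of a determinant, we get
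\[
\E|\det(\diag\{b_i\}+W-z)|^2=\sum_{I\subset\{1,\dots,m\}}|I|!\,v^{|I|}\prod_{i\notin I}|b_i-z|^2=\frac1v\int_0^\infty e^{-x/v}\prod_{i\le m}(|b_i-z|^2+x)\,dx.
\]
Put $v_0=(\sigma_m-C_0)^{-1}$ and $v_1=(\sigma_m-C_0-1)^{-1}$. Using $1+y\le e^y$ for the factors with $i>L_0$, and then (\ref{L0}), we find
\[
\mu_m(v_1)\le v_1^{-1}\int_0^\infty e^{-x}(C+x)^{L_0}dx\le C\log m .
\]
Since the coefficients are nonnegative, $\mu_m^{(l)}(v)\le l!\,\mu_m(v_1)(v_1-v_0)^{-l}$ for $v\le v_0$. It remains to note that $v_1-v_0\ge c\log^{-2}m$.
\end{proof}

\section{Proof of the main results}\label{s:5}

\subsection{Proof of Proposition \ref{p:det}}
By Proposition \ref{p:red}, for each test function the sequences $\E\Phi(F_n)$ and $\E\Phi(F^{(L)})$ converge to a common limit. Let $\Pi_j$ be the orthogonal projection of $\cH$ onto polynomials of degree at most $j$, and put
\begin{equation}\label{Phi_j}
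\Phi_j(F)=\|F-\Pi_jF\|^2/\|F\|^2.
\end{equation}
These are test functions with $C_2$ independent of $j$, and $\E\Phi_j(F^{(L)})\to0$ as $j\to\infty$ for each $L$. Hence $\lim_j\limsup_n\E\Phi_j(F_n)=0$.

By Lemma \ref{l:zeros}, the zeros of $F_n$, which are the eigenvalues in $|z|<R$, converge in law. The limit is determined by the sequence $F^{(L)}$, and so by $(b^\infty,\kappa)$; to compare two sequences with the same $(b^\infty,\kappa)$, use a common $C_0$. As $R$ is arbitrary, the whole process converges. For $\kappa=\infty$ we have $F^{(L)}=\prod_{i\le L_0}(b_i^\infty-z)$, which gives the last assertion. \qed

\medskip
Apply Propositions \ref{p:det} and \ref{p:repr} to the truncations $(b_1^\infty,\dots,b_n^\infty)$, with $\kappa_n=\kappa<\infty$ and Gaussian $X$. All moments of the local counts are bounded, so the correlation functions of $\Xi(b^\infty,\kappa)$ are $p_k(\cdot\,;b^\infty,\kappa)$. The law of $\Xi(b^\infty,\kappa)$ is also continuous in $\kappa\in(-\infty,\infty]$. Indeed, if $\kappa^{(j)}\to\kappa$, approximate $\Xi(b^\infty,\kappa^{(j)})$ within $1/j$, in a metric for convergence in law, by a truncation of size $n_j\uparrow\infty$, and apply Proposition \ref{p:det} along $n_j$.

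\subsection{Proof of Theorem \ref{t:1}}
Before ordering, the points $b_i$ of (\ref{scaled}) are iid, with total intensity
\[
\varrho_n(w)=(\pi\rho_0)^{-1}\rho\big(z_0+w/\sqrt{\pi\rho_0n}\big).
\]
We use only that
\begin{equation}\label{int}
\varrho_n\le C,\qquad\varrho_n(w)=0\ \text{ for }|w|^2>Cn,\qquad\varrho_n(w_n)\to1/\pi\ \text{ whenever }w_n=o(\sqrt n).
\end{equation}
Ordering the points does not change the law of $X$. By (\ref{s_n}) and (\ref{kappa}),
\[
s_n=\E\sigma_n-1/t,\qquad\kappa_n=-s_n-(\sigma_n-\E\sigma_n).
\]
Define $\Xi_s$ by sampling a Poisson process $b$ of intensity $1/\pi$ and then $\Xi(b,-s-\sigma(b))$.

(i), (ii). By Lemma \ref{l:conf} and the Skorokhod theorem, every subsequence has a further subsequence along which the configurations can be coupled so that (B1)--(B3) hold almost surely, with a random $C_0$. The limit $b^\infty$ is Poisson, and $\kappa=-s-\sigma(b^\infty)$ in case (i), while $\kappa=+\infty$ in case (ii). Apply Proposition \ref{p:det} conditionally on the configurations and take the expectation.

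(iii). The function
\begin{equation}\label{kbar}
\bar\kappa(u):=\E\kappa(u)=-s_n+\int\Big(\frac1{1+|w|^2}-\frac1{u^2+|w|^2}\Big)\varrho_n(w)\,d^2w
\end{equation}
increases from $-s_n$ at $u=1$ to $1/t$ at infinity. Let $u=u_n$ be its zero. Then $s_n\le C\log u$ and $1/t\le n/u^2$, so $u\to\infty$ and $u=o(\sqrt n)$. By (\ref{int}), dominated convergence and Chebyshev's inequality,
\[
u^{-2}\sum_if(b_i/u)\to\pi^{-1}\int f(w)\,d^2w
\]
in probability for every bounded integrable $f$. Take for $f$ the functions $\mathbf 1_{|w|\le1}$, $(1+|w|^2)^{-3/2}$, $(1+|w|^2)^{-2}$ and $w(1+|w|^2)^{-2}$. In addition, $\kappa(u)$ has mean zero and variance at most $Cu^{-2}$.

Thus for each $\epsilon>0$ there are events of probability at least $1-\epsilon$ on which (\ref{cond}) holds uniformly. Proposition \ref{p:saddle} applies to any sequence of configurations chosen from these events. So the conditional law of $\Xi^{(n)}$ converges to the Ginibre process uniformly on them, and (iii) follows. \qed

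\subsection{Proof of Theorem \ref{t:2}}
Under the coupling above, Proposition \ref{p:repr} gives almost sure, locally uniform convergence of the conditional correlation functions. It suffices to prove that
\begin{equation}\label{UI}
\limsup_{n\to\infty}\E\Big(\sup_{|\zeta_j|\le R}\Big|\int\cI\,dQ\,dS\,dT_+\Big|\Big)^2<\infty.
\end{equation}
Indeed, the expectations then converge locally uniformly to (\ref{p^s}) for all $k$. All moments of the local counts are therefore bounded, and the limits are the correlation functions of $\Xi_s$. We also obtain $p_k^s\le C|\Delta|^2$ on compact sets.

Put $\kappa^\pm(u)=\kappa(u)\pm C_1e(u)$, with $C_1$ from (\ref{kz}). Let $v$ be the least of the numbers $1,2,4,\dots$ for which $\kappa^-(v)\ge0$. The integral does not depend on $u$, so (\ref{apriori}) with $u=v$ bounds the supremum in (\ref{UI}) by
\[
C\,e(1)^r(1+|b_J|)^C\exp\{Cv^2(1+\kappa^+(v))\}.
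\]
For sums over iid points,
\begin{equation}\label{mgf}
\E\exp\Big\{\sum_if(b_i)-\int f\varrho_n\Big\}\le\exp\int(e^f-1-f)\varrho_n.
\end{equation}
So $e(1)$ has bounded moments of all orders, and by Lemma \ref{l:conf} the same is true of $|b_J|$. The summands in $u^2\kappa^\pm(u)$ are $O(u^2/\lambda_i^2)$, and $\E e(u)\le C/u$. Hence (\ref{mgf}) gives, for every real $\theta$,
\[
\E\exp\{\theta u^2\kappa^\pm(u)\}\le\exp\{\theta u^2\bar\kappa(u)+C_\theta u^2\}.
\]
Fix $q>0$. On the event $v=2u$ we have $1\le\exp\{-(4q+1)u^2\kappa^-(u)\}$. Also $\bar\kappa(2u)\le\bar\kappa(u)+C$ by (\ref{kbar}). The Cauchy--Schwarz inequality now yields
\[
\E\,\mathbf 1_{v=2u}\exp\{qv^2(1+\kappa^+(v))\}\le\exp\{-u^2(\bar\kappa(u)-C_q)\},
\]
and the event $v=1$ contributes a bounded amount. The function $\bar\kappa$ is increasing, and $\bar\kappa(u)\to\log u^2-s$ for fixed $u$. So $\bar\kappa(u)\ge C_q+1$ for $u\ge u_0$ and $n\ge n_0$, and the sum over $u=1,2,4,\dots$ is bounded. H\"older's inequality gives (\ref{UI}). \qed

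\subsection{Proof of Theorem \ref{t:3}}
A fixed translation or rotation of the points $b_i$ preserves (\ref{int}). It changes $s_n$ by $o(1)$, since $(1+|w-\zeta|^2)^{-1}-(1+|w|^2)^{-1}$ is integrable and has integral zero. In the Gaussian case it moves the spectrum, in law, in the same way. This proves the invariance.

Continuity in $s$ and the Poisson limit follow from the continuity of $\Xi(b,\kappa)$ in $\kappa\in(-\infty,\infty]$. Let $s^{(j)}\to+\infty$. By Theorem \ref{t:1}(i) we can choose $n_j\uparrow\infty$ such that the Gaussian ensemble with $s_{n_j}=s^{(j)}$ has $\tau_{n_j}\le1/j$ and is within $1/j$ of $\Xi_{s^{(j)}}$. Then Theorem \ref{t:1}(iii) gives the Ginibre limit. The bound on $p_2^s$ follows from $p_2^s\le C|\Delta|^2$ and translation invariance.

For the other assertions we write out (\ref{p_k}) for $k=1$. With $x=|Q|^2$ and $d_i=|b_i-\zeta|^2$,
\begin{gather}\label{p1}
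p_1(\zeta;b,\kappa)=\frac1\pi\int_0^\infty dx\int_{\Re P=u^2}\frac{dP}{2\pi i}\;\Omega\,\cW,\qquad
\Omega=e^{\kappa(P-x)}\prod_i\frac{d_i+x}{d_i+P}\,e^{(P-x)/(1+|b_i|^2)},\\
\cW=\sum_{i,j}\frac{(1+\delta_{ij})\big(x+\overline{(b_i-\zeta)}(b_j-\zeta)\big)}{(d_i+x)(d_j+x)(d_i+P)(d_j+P)}.\notag
\end{gather}

\textit{Intensity.} Take $\zeta=0$, $\kappa=-s-\sigma(b)$ and $\log u^2>s$. The $d_i$ form a Poisson process of rate $1$ on $(0,\infty)$, and
\[
\Omega=e^{s(x-P)}\lim_{y\to\infty}(1+y)^{P-x}\prod_{d_i\le y}\frac{d_i+x}{d_i+P}.
\]
The formula $\E\prod f(d_i)=\exp\int(f-1)$ shows that these truncations are bounded in $L^2$, and that
\[
\E\Omega=e^{(x-P)(s-\log P)},\qquad
\E|\Omega|=e^{(x-u^2)(s-\log u^2)}\exp\Big\{-\int_0^\infty\Big(\frac{y+x}{y+u^2}-\frac{y+x}{|y+P|}\Big)dy\Big\}.
\]
In particular, $\E|\Omega|\le Ce^{-cx-c|S|}$. Adding a point with $|b|^2=y$ multiplies $\Omega$ by $(y+x)/(y+P)$. The Mecke formula therefore gives $\E|\Omega\cW|\le C(1+x)\E|\Omega|$, so Fubini's theorem applies. The terms $\bar b_ib_j$ with $i\ne j$ vanish after the angular integration, and
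\[
\E\,\Omega\cW=\E\Omega\cdot\Big[x\Big(\int_0^\infty\frac{dy}{(y+P)^2}\Big)^2+2\int_0^\infty\frac{dy}{(y+P)^3}\Big]=\frac{x+1}{P^2}\,\E\Omega.
\]
Integrate over $x$ and substitute $w=P(\log P-s)$. The new contour crosses the real axis once, upwards, at a positive point, and $\Re w\to-\infty$ at both ends. Hence
\[
p_1^s=\frac1\pi\int\frac{dP}{2\pi i}\,\frac{1+\log P-s}{P^2(\log P-s)^2}\,e^{P(\log P-s)}=\frac1\pi\int\frac{e^w\,dw}{2\pi i\,w^2}=\frac1\pi.
\]

\textit{Holes.} With probability $e^{-4\ell^2}$ there is no $b_i$ in the disc $|w|\le2\ell$. Given this event, Chebyshev's inequality shows that with probability tending to $1$ as $\ell\to\infty$,
\[
\kappa=-s-\sigma(b)\ge\log\ell,\qquad\ell\sum_i|b_i|^{-3}\le2,\qquad|b_2|\le3\ell.
\]
For such $b$ and $|\zeta|\le\ell$, the integrand in (\ref{p1}) is analytic for $\Re P>-\ell^2$ and is $O(S^{-2})$ in vertical strips. Move the contour to $\Re P=-6$. There $|\cW|\le C(1+x)$ and
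\[
\Big|\frac{d_i+x}{d_i+P}\,e^{(P-x)/(1+|b_i|^2)}\Big|\le\Big(1+\frac{S^2}{d_i^2}\Big)^{-1/2}\exp\Big\{(x+6)\Big(\frac1{d_i-6}-\frac1{1+|b_i|^2}\Big)\Big\}.
\]
The last difference is at most $C\ell|b_i|^{-3}$, so $|\Omega|\le(1+cS^2/\ell^4)^{-1}e^{-(x+6)(\log\ell-C)}$. Thus $p_1(\zeta;b,\kappa)\le C\ell^{-4}$, and $\Xi(b,\kappa)$ has a point in $|\zeta|<\ell$ with probability at most $C\ell^{-2}$. This proves (\ref{neither}). \qed

\section{Appendix}

\begin{lemma}\label{l:zeros}
Let $F_n$ be random nonzero elements of $\cH$. Suppose that $\E\Phi(F_n)$ converges for every test function $\Phi$, and that $\lim_j\limsup_n\E\Phi_j(F_n)=0$, with $\Phi_j$ from (\ref{Phi_j}). Then the zeros of $F_n$ in $|z|<R$ converge in law, and the limit is determined by the numbers $\lim_n\E\Phi(F_n)$.
\end{lemma}
\begin{proof}
Let $f_n=e^{i\varphi}F_n/\|F_n\|$, with an independent uniform $\varphi$. For each $n$ we have $\E\Phi_j(f_n)\downarrow0$ as $j\to\infty$, so the hypothesis gives $\sup_n\E\Phi_j(f_n)\to0$. Given $\epsilon>0$, choose $j_l$ with $\sup_n\E\Phi_{j_l}(f_n)\le\epsilon4^{-l}$. The unit vectors $f$ with $\Phi_{j_l}(f)\le2^{-l}$ for all $l\ge1$ form a compact set, which contains $f_n$ with probability at least $1-\epsilon$. Thus $(f_n)$ is tight.

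Consider a monomial in the Taylor coefficients of $f_n$ and their conjugates. If it is not invariant under phases, its mean is zero. Otherwise it is a linear combination of test functions of $F_n$. The coefficients are bounded, so these moments determine the limit, and $f_n$ converges in law to a random unit vector. Convergence in $\cH$ implies locally uniform convergence in the disc. By Hurwitz's theorem, the counting measure of zeros is a continuous function on $\cH\setminus\{0\}$, which completes the proof.
\end{proof}

\begin{lemma}\label{l:conf}
Let $b^{(n)}$ consist of $n$ iid points, ordered by modulus, whose intensity satisfies (\ref{int}). Then:
\begin{enumerate}
\item[(a)] the least $C_0$ such that $C_0^{-1}i\le1+|b_i|^2\le C_0i$ for all $i\le n$ is tight, and for fixed $J$ each moment of $|b_J|$ is bounded;
\item[(b)] $(\log n)^{-1}\sum_{|b_i|>1}b_i^{-2}\to0$ in probability;
\item[(c)] $(b^{(n)},\sigma_n-\E\sigma_n)$ converges in law, coordinatewise, to $(b,\sigma(b))$, where $b$ is the Poisson process of intensity $1/\pi$.
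\end{enumerate}
\end{lemma}
\begin{proof}
All points satisfy $|b_i|^2\le Cn$. For $x\le Cn$ and large $n$, the number of points with $|b_i|^2\le x$ is binomial, with mean between $cx$ and $C'x$. By the Chernoff bound it lies between $cx/2$ and $2C'x$, except with probability $2e^{-c'x}$. This bounds the moments of $|b_J|$, and a union bound over dyadic $x\ge x_0$ gives the rest of (a).

The sum in (b) has bounded variance. Since $w^{-2}$ has zero mean on circles, the expectation of the sum is
\[
\int_{1<|w|^2\le Cn}w^{-2}\big(\varrho_n(w)-1/\pi\big)\,d^2w.
\]
By (\ref{int}), the region $|w|^2\le n/\log n$ contributes $o(\log n)$, and the rest contributes $O(\log\log n)$.

Finally, $\varrho_n\to1/\pi$ locally uniformly, so the points converge to the Poisson process, jointly with the part of $\sigma_n-\E\sigma_n$ coming from $|b_i|^2\le x$. The remaining part has variance at most $C/x$, uniformly in $n$. This proves (c).
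\end{proof}

\end{document}
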